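# Partial hyperbolicity on every closed 3-manifold

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every closed 3-manifold, including the sphere, carries a partially hyperbolic diffeomorphism with splitting $E^{cs}\oplus E^u$ and $\dim E^u=1$. In any dimension $d\ge 3$, such a diffeomorphism exists if and only if the Euler characteristic vanishes. It can be chosen isotopic to the identity, with $E^u$ homotopic to any given non-vanishing vector field. In dimension three, no foliation is transverse to the unstable bundle of our examples, which answers negatively Potrie's question on almost dynamical coherence. The same mechanism gives robustly incoherent examples isotopic to Anosov automorphisms of $\mathbb T^3$.

## Notations

- $M$ is a closed connected Riemannian manifold of dimension $d\geq 3$. Maps and vector fields are $C^\infty$ unless we say otherwise, and $S^1=\mathbb R/\mathbb Z$.
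- $X_t$ is the flow of a vector field $X$. The *length* of an orbit segment is its duration.
- If $E$ is a $Df$-invariant bundle, $Df|_{TM/E}$ is the map induced on the quotient.
- A *trapping region* for $f$ is a non-empty compact set $N$ with $f(N)\subset \operatorname{Int}N$.
- A *foliation* is a $C^0$ foliation with $C^1$ leaves tangent to a continuous distribution.
- The symbol $\square$ closes a proof, and $\diamondsuit$ closes a definition or a remark.

## 1. Introduction and presentation of results

### 1.1. Historical account and context

We call a diffeomorphism $f$ of $M$ *partially hyperbolic* if there are a continuous invariant splitting $TM=E^{cs}\oplus E^u$ with $\dim E^u=1$ and an integer $n>0$ such that
$$\|Df^n|_{E^u(p)}\|>\max\{1,\|Df^n|_{E^{cs}(p)}\|\}\qquad \forall p\in M .$$
It is *absolutely* partially hyperbolic if there are $c>0$ and $1<\sigma<\rho$ such that $\|Df^n|_{E^{cs}}\|\le c\sigma^n$ and $\|Df^n|_{E^u}\|\ge c^{-1}\rho^n$ at every point, for every $n\ge0$. In dimension three, $f$ is *strongly* partially hyperbolic if both $f$ and $f^{-1}$ are partially hyperbolic.

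In dimension three, robust transitivity forces a splitting $E^{cs}\oplus E^u$ for $f$ or for $f^{-1}$ (Díaz, Pujals and Ures [DPU]). This raised the problem of deciding which manifolds support such a splitting.

The known obstructions rely on Novikov's theorem. Brin, Burago and Ivanov [BBI, BI] observed that a foliation transverse to $E^u$ has no Reeb components. Burago and Ivanov [BI] built such a foliation in the strongly partially hyperbolic case, and so excluded that case from $S^3$.

In his thesis [P1], Potrie called a partially hyperbolic diffeomorphism *almost dynamically coherent* if some codimension one foliation is transverse to $E^u$. He proved that this property is open and closed among partially hyperbolic diffeomorphisms. He also proved that, in the Anosov isotopy classes of $\mathbb T^3$, it implies *dynamical coherence*, that is, the existence of an invariant foliation tangent to $E^{cs}$. The last chapter of the thesis asks the following.

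**Question 1.** In dimension three, does partial hyperbolicity imply almost dynamical coherence?

**Question 2.** On a 3-manifold other than $\mathbb T^3$, does every isotopy class that contains a partially hyperbolic diffeomorphism contain a strongly partially hyperbolic one?

**Question 3.** Can a partially hyperbolic diffeomorphism of $\mathbb T^3$ be isotopic to an Anosov automorphism without being joined to it by a path of partially hyperbolic diffeomorphisms?

The thesis presents the first question as the main one, with $S^3$ as the outstanding case. See also [P2, §4.2] and the survey [HP]. The existence of a path as in Question 3 is the hypothesis of the coherence theorem of [FPS]. Partially hyperbolic diffeomorphisms of simply connected manifolds were first found in dimension six [GOR]. We know of no earlier example on $S^3$ or on $S^2\times S^1$.

### 1.2. Existence of partially hyperbolic diffeomorphisms

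Our main result says that the existence of a line field is the only restriction on the manifold (see Theorem 4.1).

**Theorem.** *A closed connected manifold of dimension $d\ge3$ admits a partially hyperbolic diffeomorphism if and only if its Euler characteristic is zero. In particular, every closed 3-manifold admits one.*

The examples are absolutely partially hyperbolic, isotopic to the identity and arbitrarily $C^0$-close to it. Their unstable bundles realize every homotopy class of non-vanishing vector fields. By contrast, a partially hyperbolic diffeomorphism of $\mathbb T^2$ acts hyperbolically in homology [P1]. The case of $S^3$, together with [BI], answers Question 2 negatively.

### 1.3. Almost dynamical coherence

Question 1 has a negative answer on every 3-manifold (see Corollary 5.2).

**Theorem.** *Every closed 3-manifold has a non-empty $C^1$-open set of partially hyperbolic diffeomorphisms which are not almost dynamically coherent.*

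The next result answers Question 3. It also shows that almost dynamical coherence cannot be removed from the hypotheses of Potrie's coherence theorem (see Theorem 5.3).

**Theorem.** *There are partially hyperbolic diffeomorphisms of $\mathbb T^3$, isotopic to an Anosov automorphism $A$ with one-dimensional unstable bundle, which are robustly not dynamically coherent. No path of partially hyperbolic diffeomorphisms joins them to $A$.*

All our examples have proper trapping regions, so none is transitive. Concerning robust transitivity on $S^3$ [P3, Question 1], they show only that partial hyperbolicity by itself cannot exclude it.

### 1.4. The idea and its sources

We start with a non-singular flow and intercept its orbits with finitely many small transverse annuli, as Wilson did [W]. We then build a diffeomorphism for which the core circles of the annuli are attracting. Away from the annuli it preserves the flow lines and stretches them strongly. Near each circle it preserves a foliation with linear holonomy.

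Next we replace each attracting circle by a suspended derived-from-Anosov attractor, of the kind used by Franks and Williams [FW]. This attractor lives in the exterior of the figure-eight knot [BW, YY], and its invariant foliation matches the one around the circle. The circles are unknotted and have trivial framing, so the replacement does not change the manifold.

Trading a circle for a Denjoy-like set recalls Schweitzer's plug [S]. Obtaining a global splitting from transversality between an attractor and a repeller is also a known principle, see [FW, BPP]. What is new here is that these pieces can be made to fit on an arbitrary manifold.

### 1.5. Organization of the paper

Section 2 contains a criterion for partial hyperbolicity and a description of the attractor. Section 3 presents the surgery mechanism, and Section 4 applies it to an arbitrary manifold. Section 5 deals with foliations and with $\mathbb T^3$. A reader interested only in dimension three may ignore the factor $\mathbb T^{d-3}$ throughout.

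## 2. Preliminaries

### 2.1. A criterion for partial hyperbolicity

Let $N$ be a trapping region for a diffeomorphism $f$ of $M$. Consider the compact invariant sets
$$\Lambda=\bigcap_{n\ge0}f^n(N),\qquad R=M\setminus\bigcup_{n\ge0}f^{-n}(N).$$

**Lemma 2.1.** *Let $E$ be a continuous invariant hyperplane field on $M\setminus R$, and let $L$ be a continuous invariant line field on $M\setminus\Lambda$. Assume that they are transverse on $M\setminus(\Lambda\cup R)$. Assume also that there are $c>0$ and $1<\sigma<\rho$ such that, for every $n\ge0$:*

- *$\|Df^n|_E\|\le c\sigma^n$ and $\|Df^n|_{TM/E}\|\ge c^{-1}\rho^n$ on $\Lambda$;*
- *$\|Df^n|_{TM/L}\|\le c\sigma^n$ and $\|Df^n|_L\|\ge c^{-1}\rho^n$ on $R$.*

*Then $f$ is absolutely partially hyperbolic, and its bundles $E^{cs}$ and $E^u$ extend $E$ and $L$.*

**Proof.** Fix $m$ with $c^2(\sigma/\rho)^m<1/2$. After replacing $N$ by a forward iterate, we have $\|Df^m|_E\|\le\frac12\|Df^m|_{TM/E}\|$ on $N$.

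A line transverse to $E$ is the graph of a linear map $E^\perp\to E$. Over $N$, the action $\Gamma$ of $Df^m$ on these maps is affine on each fiber, with Lipschitz constant at most $1/2$. Hence there is a unique continuous $\Gamma$-invariant section over $\Lambda$. By uniqueness it is $Df$-invariant.

Extend this section by $L$ to an invariant section $u$ over $N$. The section $u$ is bounded on the compact set $N\setminus \operatorname{Int}f^m(N)$. Since $\Gamma$ contracts, $u$ is bounded on $N$. If $u_0$ is the zero section, then
$$|u-\Gamma^ku_0|\le 2^{-k}\sup|u|\quad\text{on } f^{mk}(N).$$
This set is a neighborhood of $\Lambda$ on which $\Gamma^ku_0$ is continuous. Thus $u$ is continuous at the points of $\Lambda$. We have extended $L$ to a continuous invariant line field on $M$, transverse to $E$.

The set $M\setminus\operatorname{Int}N$ is a trapping region for $f^{-1}$, with maximal invariant set $R$. Hyperplanes transverse to $L$ are graphs of maps $L^\perp\to L$. Near $R$, the map $Df^{-m}$ contracts these graphs by the factor $\|Df^m|_{TM/L}\|/\|Df^m|_L\|\leq 1/2$. The same argument therefore extends $E$, and we get a continuous invariant splitting $TM=E\oplus L$.

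The angle between $E$ and $L$ is bounded below. So, after changing $c$, we have $\|Df^n|_E\|\le c\sigma^n$ and $\|Df^n|_L\|\ge c^{-1}\rho^n$ on $\Lambda\cup R$. Choose $\sigma<\sigma'<\rho'<\rho$. For some $\ell$, the inequalities $\|Df^\ell|_E\|<(\sigma')^\ell$ and $\|Df^\ell|_L\|>(\rho')^\ell$ hold on an open neighborhood $O$ of $\Lambda\cup R$.

For some $j$ we have $M\setminus O\subset f^{-j}(N)\setminus f^j(N)$, so every orbit has at most $2j$ points outside $O$. This gives the required estimates on $M$, with rates $\sigma'$ and $\rho'$. $\square$

### 2.2. The figure-eight attractor

Let $A_0=\begin{pmatrix}2&1\\1&1\end{pmatrix}$ and $\lambda=(3+\sqrt5)/2>2$. In suitable linear coordinates, $A_0(u,v)=(u/\lambda,\lambda v)$.

Choose a function $q$ with small support such that $q(u)=(2-1/\lambda)u$ near $0$ and $-1/\lambda<q'\le 2-1/\lambda$. Choose a bump function $0\le\beta\le1$ with small support, equal to $1$ near $0$. Let $P$ be the diffeomorphism of $\mathbb T^2$ given near the origin by
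$$P(u,v)=\big(u/\lambda+\beta(v)q(u),\ \lambda v\big)$$
and equal to $A_0$ elsewhere. It multiplies $dv$ by $\lambda$, and it multiplies $\partial_u$ by a factor in $(0,2]$. Close to the origin, $P(u,v)=(2u,\lambda v)$.

Let $M_P$ be the quotient of $\mathbb T^2\times\mathbb R$ by $(\zeta,t+1)\sim(P\zeta,t)$, and let $\varphi_t$ be the suspension flow. The form $\alpha=\lambda^t\,dv$ is well defined on $M_P$. Its kernel is spanned by $\partial_u$ and $\partial_t$. Therefore, for some $c>0$,
$$\varphi_t^*\alpha=\lambda^t\alpha,\qquad \|D\varphi_t|_{\ker\alpha}\|\le c\,2^t\qquad(t\ge0).\tag{1}$$

The origin gives a repelling closed orbit $\gamma$. Near $\gamma$ we use the coordinates $\theta=t \bmod 1$, $x=2^tu$, $y=\lambda^tv$. The flow and the form become
$$Y_t(\theta,x,y)=(\theta+t,\,2^tx,\,\lambda^ty),\qquad \alpha=dy-(\log\lambda)\,y\,d\theta .\tag{2}$$
Using the flow, we extend these coordinates to an identification of $S^1\times\mathbb R^2$ with the open set $W^u(\gamma)$ of points whose past orbit converges to $\gamma$. Both formulas in (2) hold on this whole set.

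Put $V=\{x^2+y^2<1\}$. Then $M_P\setminus V$ is a trapping region for $\varphi_t$ for every $t>0$. Its maximal invariant set is $\Lambda_0=M_P\setminus W^u(\gamma)$. We will not need $\Lambda_0$ to be hyperbolic.

The next fact is classical. We include the argument because the slope is essential for us.

**Lemma 2.2.** *Glue a solid torus to $M_P\setminus V$ so that the circles $(x,y)=\mathrm{const}$ of $\partial V$ bound meridian discs. The resulting manifold is $S^3$.*

**Proof.** Let $e$ be an unstable eigenvector of $A_0$ with positive entries. Let $\Phi$ be a diffeomorphism of $\mathbb T^2$ which fixes $0$ and is such that $D_0\Phi(e)$ has positive entries. The straight segment from $D_0\Phi(e)$ to $e$ defines a framing of the corresponding closed orbit in the mapping torus of $\Phi$. The result of surgery on this framed curve does not change when $\Phi$ moves by an isotopy within this class of maps. For $\Phi=P$ it is the manifold in the statement.

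Scaling $q$ to zero joins $P$ to $A_0$ within this class. The map $A_0$ is the composition of $(s_1,s_2)\mapsto(s_1+\psi(s_2),s_2)$ and $(s_1,s_2)\mapsto(s_1,s_2+\psi(s_1))$, with $\psi(s)=s$. Deform $\psi$ linearly to a non-decreasing function which vanishes near $0$ and satisfies $\psi(s+1)=\psi(s)+1$. Throughout the deformation, the derivative at the origin is invertible and has non-negative entries.

We arrive at a product of two Dehn twists of opposite signs along curves that meet once. It is the identity near $0$, and the framing is the product framing. The surgered manifold is thus the open book with this monodromy on the punctured torus. This open book is a plumbing of two Hopf bands, so the manifold is $S^3$. Its binding is the figure-eight knot. $\square$

## 3. A mechanism for producing partial hyperbolicity

### 3.1. Description of the mechanism

Let $\mathbb D^2\subset\mathbb C$ be the closed disc of radius $8$, and let $\mathbb B=\mathbb D^2\times[-4,4]$. We write the points of $\mathbb B$ off the vertical axis as $\big((4+x)e^{2\pi i\theta},y\big)$. In this way the solid torus $V$ and the form $\alpha$ of (2) also make sense in $\mathbb B$.

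**Definition 3.1.** A *box* in $M$ is an embedded copy of $\mathbb B\times\mathbb T^{d-3}$, with coordinates $(\theta,x,y,\xi)$. Its *core* is $\{x=y=0\}$. When $d=3$, a box is a ball and its core is a circle. $\diamondsuit$

Consider a diffeomorphism $g$ of $M$ and a non-empty finite family of pairwise disjoint boxes. Let $C$ be the union of their cores. We make the following assumptions.

**(H1)** Near $C$, we have $g(\theta,x,y,\xi)=(\theta,x/2,y/\lambda,\xi)$.

**(H2)** There is a continuous $Dg$-invariant line field $L$ on $M\setminus C$, which is transverse to $\ker\alpha$ near $C$.

**(H3)** Let $R$ be the set of points whose forward orbit does not converge to $C$. There are $c>0$ and $1<\sigma<\rho$ such that, on $R$ and for all $n\ge0$,
$$\|Dg^n|_{TM/L}\|\le c\sigma^n,\qquad\|Dg^n|_L\|\ge c^{-1}\rho^n .$$

No expansion or domination is required in the basin of $C$.

**Proposition 3.2.** *Assume (H1)–(H3). Then there are a compact set $\Lambda$ in the interior of the boxes, a diffeomorphism $H:M\setminus C\to M\setminus\Lambda$, and an absolutely partially hyperbolic diffeomorphism $f$ of $M$, such that*
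$$f=H\circ g\circ H^{-1}\quad\text{and}\quad E^u=DH(L)\qquad\text{on }M\setminus\Lambda .$$
*The map $H$ is the identity outside the boxes and sends each box into itself. Moreover:*

*(a) The interior of each box contains a trapping region for $f$.*

*(b) Suppose that some isotopy $g_t$ from the identity to $g$ equals $(\theta,2^{-t}x,\lambda^{-t}y,\xi)$ on a fixed neighborhood of $C$. Then $f$ is isotopic to the identity.*

*(c) Let $U=\{|x|\le3,\ |y|\le3\}$. Suppose that $L$ is oriented and that, in each box, $\alpha$ is positive on $L$ over $U\setminus C$, while $L$ is positively spanned by $\partial_y$ outside $\operatorname{Int}U$. Then $E^u$ is oriented. Read in the coordinates of a box, its homotopy class relative to the boundary is the same for all the boxes.*

### 3.2. Surgery inside a ball

Define $T>0$ by $2^T=\sigma$. Every orbit of $Y_t$ in $S^1\times(\mathbb R^2\setminus\{0\})$ crosses $\partial V$ exactly once, and does so transversally. So the formula
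$$J(Y_t(p))=Y_{-Tt}(p),\qquad p\in\partial V,\ t\in\mathbb R,$$
defines a diffeomorphism of this set. It exchanges the two sides of $\partial V$, and it satisfies
$$J\circ Y_{-1}=Y_T\circ J.\tag{3}$$

At a point of $\partial V$, the derivative $DJ$ is the identity on $T\partial V$ and multiplies the generator of $Y_t$ by $-T$. This generator lies in $\ker\alpha$, so $J^*\alpha=\alpha$ at such a point. Since $Y_t^*\alpha=\lambda^t\alpha$, it follows that
$$J^*\alpha\ \text{ is everywhere a positive multiple of }\alpha.\tag{4}$$

Remove the core from $\mathbb B$, and attach the open manifold $M_P\setminus\overline V$ by identifying each $p\in V\setminus\{x=y=0\}$ with $J(p)\in W^u(\gamma)$. Call the result $\mathbb B^\sharp$. As a set, $\mathbb B^\sharp$ is $\mathbb B$ with its core replaced by $\Lambda_0$. As a manifold, it is the union of $\mathbb B\setminus V$ and $M_P\setminus V$, glued by the identity of $\partial V$.

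**Lemma 3.3.** *There is a diffeomorphism $\mathbb B^\sharp\to\mathbb B$ which is the identity near the boundary.*

**Proof.** View $\mathbb B$ inside $\mathbb R^3\subset S^3$. Then $V$ is a standard unknotted solid torus. Its complement is a solid torus whose meridians are the horizontal circles $(x,y)=\mathrm{const}$. By Lemma 2.2, the surgery turns $S^3$ into a manifold diffeomorphic to $S^3$.

Take a smooth ball in $\operatorname{Int}\mathbb B$ that contains $\overline V$ in its interior. The closure of its exterior is a ball embedded in both spheres. By the disc theorem, and after composing with a reflection if necessary, the diffeomorphism between the spheres can be chosen to be the identity on this exterior ball. $\square$

### 3.3. Proof of Proposition 3.2

Fix an identification of $\mathbb B^\sharp$ with $\mathbb B$ as in Lemma 3.3. Use it in every box, multiplied by the identity of $\mathbb T^{d-3}$. This gives the set $\Lambda$, which consists of one copy of $\Lambda_0\times\mathbb T^{d-3}$ in each box. It also gives the diffeomorphism $H:M\setminus C\to M\setminus\Lambda$. Near $C$, the map $H$ is $J\times\mathrm{id}$.

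Since $\theta$ is defined modulo $1$, (H1) says that $g=Y_{-1}\times\mathrm{id}$ near $C$. By (3), the map $HgH^{-1}$ agrees with $\varphi_T\times \mathrm{id}$ near $\Lambda$. It therefore extends to a diffeomorphism $f$ of $M$. For large $t$, the sets $\varphi_t(M_P\setminus V)\times\mathbb T^{d-3}$ are trapping regions for $f$, and this proves (a). Let $N$ be their union. The pair of invariant sets associated to $N$ in §2.1 is $\Lambda$ and $H(R)$.

On $N$, let $E=\ker\alpha$, which includes the directions of $\mathbb T^{d-3}$. This hyperplane field is invariant, and pulling it back by $f$ extends it to $M\setminus H(R)$. If $t$ is large, (H2) and (4) show that $DH(L)$ is transverse to $E$ on $N\setminus\Lambda$. By invariance they are transverse on $M\setminus(\Lambda\cup H(R))$.

By (1), on $\Lambda$ the growth rate along $E$ is at most $2^T=\sigma$, and the rate on $TM/E$ is $\lambda^T>\sigma$. The estimates of (H3) pass to $H(R)$, because $H$ is a diffeomorphism near the compact set $R$. Lemma 2.1 applies with the rates $\sigma<\min\{\rho,\lambda^T\}$. So $f$ is absolutely partially hyperbolic and $E^u$ extends $DH(L)$.

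We now prove (b). If a diffeomorphism $h$ agrees near $C$ either with the identity or with the map in (H1), write $h^\sharp$ for the smooth extension of $HhH^{-1}$ to $M$. Take a vector field compactly supported in $V$ which, near the core, equals
$$Z^0=-(\log2)\,x\,\partial_x-(\log\lambda)\,y\,\partial_y .$$
Let $G_t$ be the flow it defines in all the boxes, acting trivially on $\xi$.

The maps $g_tG_t^{-1}$ are the identity on a fixed neighborhood of $C$. So $(g_tG_t^{-1})^\sharp$ is an isotopy from the identity to $f\circ(G_1^\sharp)^{-1}$. In each box, $G_1^\sharp$ is the product of the identity of $\mathbb T^{d-3}$ with a diffeomorphism of the 3-ball supported in its interior. By Cerf's theorem [C], every such diffeomorphism of the 3-ball is isotopic to the identity relative to the boundary. This gives (b).

Finally we prove (c). By (4), the co-oriented hyperplane field $DH(\ker\alpha)$ extends smoothly to $U^\sharp=H(U\setminus C)\cup\Lambda$. The oriented line field $DH(L)$ is positively transverse to it, so its orientation extends over $\Lambda$.

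In a box, consider the continuous vector fields which are positively transverse to this hyperplane field on $U^\sharp$ and are positive multiples of $DH(\partial_y)$ outside $\operatorname{Int}U^\sharp$. They form a convex set of non-vanishing fields, and this set is the same in every box. It contains the positive sections of $E^u$, which proves (c). $\square$

## 4. Examples on every manifold

This section is devoted to the following result.

**Theorem 4.1.** *Let $X$ be a non-vanishing vector field on $M$. Then every $C^0$-neighborhood of the identity contains an absolutely partially hyperbolic diffeomorphism $f$ such that:*

- *$f$ is isotopic to the identity;*
- *$E^u$ is spanned by a continuous vector field homotopic to $X$ through non-vanishing fields;*
- *$f$ has a trapping region contained in an open ball.*

By Hopf's theorem, $X$ exists when $\chi(M)=0$. Conversely, a line field on $M$ gives a non-vanishing vector field on a cover of degree at most two, so $\chi(M)=0$. Hence Theorem 4.1 implies the first theorem of the introduction.

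### 4.1. Choice of the boxes

Fix $\delta>0$ such that $X$ has no closed orbit of period at most $20\delta$. Fix also an embedding of $\mathbb D^2\times\mathbb T^{d-3}$ in the interior of a round ball $\mathbf D\subset\mathbb R^{d-1}$. It exists because $\mathbb T^{d-3}$ embeds as a hypersurface of $\mathbb R^{d-2}$.

The cylinder $\mathbf D\times[-5,15]$ then contains two disjoint boxes. The first lies in $\mathbf D\times[-4,4]$ and is given by the fixed embedding. The second is its image under $(w,y)\mapsto(\iota w,y+10)$, where $\iota$ is a reflection of $\mathbf D$. The second box serves only to control the homotopy class of $E^u$.

**Lemma 4.2.** *There are finitely many pairwise disjoint embeddings of this cylinder in $M$ such that:*

**(B1)** *In each cylinder, $X$ is a positive constant multiple of $\partial_y$. The diameter of each cylinder and the time needed to cross it are smaller than $\delta$.*

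**(B2)** *Every orbit segment of length $\delta$ meets the set $\{|x|<1,\ y=0\}$ of some box.*

**(B3)** *Every orbit segment of length at most $4\delta$ meets each box in a connected, possibly empty, set.*

**Proof.** Each point lies in a small transverse disc $\Sigma$ such that the flow embeds $\Sigma\times[-5\delta,5\delta]$. By compactness we find such discs $\Sigma_1,\dots,\Sigma_m$ and compact sets $K_j\subset\operatorname{Int}\Sigma_j$ such that every orbit segment of length $\delta/2$ meets some $K_j$.

We select pairwise disjoint closed transverse discs, treating $j=1,\dots,m$ in turn. Let $z\in K_j$. The segment $X_{[0,\delta/2]}(z)$ meets the discs already selected in a finite set. So there are $t_z\in(0,\delta/2)$ and a small disc $D_z\subset\Sigma_j$ around $z$ such that $X_{t_z}(D_z)$ misses them and has diameter less than $\delta$. Identify $D_z$ with $\mathbf D$ in such a way that $z$ belongs to the open set $\{|x|<1\}$.

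Finitely many of these open sets cover $K_j$. Perturb the corresponding times $t_z$ so that they are distinct, and select the discs $X_{t_z}(D_z)$.

At the end, thicken each selected disc slightly along the flow, placing the disc at the level $y=0$. Then (B1) and (B2) hold. A segment of length at most $4\delta$ which meets a box built from $\Sigma_j$ stays in the flow box $\Sigma_j\times[-5\delta,5\delta]$. This gives (B3). $\square$

Index the boxes by $i$. Given numbers $r_i\in(1,2)$, define in the $i$-th box
$$Q_i=\{|x|\le r_i,\ |y|\le1\},\qquad S_i=\{|x|=r_i,\ |y|\le1\}.$$
The *side* $S_i$ is the part of $\partial Q_i$ which is tangent to $X$. We choose the $r_i$ so that the sides are in general position.

Let $O_i$ be the open set obtained by flowing the set $\{1<|x|<2,\ y=0\}$ of the $i$-th box for times in $(-2\delta,2\delta)$. By (B3), the function $|x|$ extends to a smooth function $a_i:O_i\to(1,2)$ with $Xa_i=0$. By Sard's theorem, almost every choice of $(r_i)$ has the following property, and we fix such a choice.

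**(B4)** For every non-empty set of indices $I$, the point $(r_i)_{i\in I}$ is a regular value of the map $(a_i)_{i\in I}:\bigcap_{i\in I}O_i\to\mathbb R^I$.

Put
$$Q=\bigcup_iQ_i,\qquad S=\bigcup_iS_i,\qquad B=M\setminus\operatorname{Int}Q .$$
By (B2), every orbit segment contained in $B$ has length less than $\delta$.

### 4.2. Making the cores attracting

**Lemma 4.3.** *There is a vector field $W$ which commutes with $X$ on a neighborhood of $B$ and satisfies $W(|x|)<0$ on $S$.*

**Proof.** Take $p\in S$, and let $\omega$ be the maximal orbit segment through $p$ contained in $B$. Let $I$ be the set of indices $i$ such that $\omega$ meets $S_i$. For $i\in I$ we have $\omega\subset O_i$ and $a_i=r_i$ on $\omega$. By (B4) the differentials $da_i(p)$, for $i\in I$, are linearly independent. So there is a vector $v\in T_pM$ on which they are all negative.

Extend $\omega$ slightly at both ends. The added pieces lie in $\operatorname{Int}Q$. In a thin flow box around the extended segment, take the constant vector field equal to $v$ at $p$. Multiply it by a non-negative bump function of the transverse coordinates which is positive at $p$. Multiply it also by a non-negative cut-off function of the time coordinate which equals $1$ near $\omega$. Call the result $W^p$.

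If the flow box is thin enough, the cut-off in time takes place in a compact subset of $\operatorname{Int}Q$. So $[W^p,X]=0$ near $B$. Also, the flow box meets only the sides $S_i$ with $i\in I$, and the constant field decreases each of the corresponding functions $a_i$. Hence $W^p(|x|)\le0$ on $S$, with strict inequality at $p$.

Since $S$ is compact, a finite sum of the fields $W^p$ has the required properties. $\square$

Multiply $W$ by a small positive constant, so that $|d\theta(W)|<1/2$ on $Q$, and so that $\|W\|$ is smaller than $\delta$ and than the distance between any two boxes.

**Lemma 4.4.** *There is a vector field $Z$, equal to $W$ outside the boxes, such that:*

**(Z1)** *$Z_t(Q)\subset\operatorname{Int}Q$ for $t>0$, and $\bigcap_{t>0}Z_t(Q)=C$. Near $C$ we have $Z=Z^0$.*

**(Z2)** *Near $B$, the bracket $[Z,X]$ is a multiple of $X$.*

**(Z3)** *On $Q$, the form $Z_t^*\alpha$ is a positive multiple of $\alpha$ for all $t\geq0$.*

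**Proof.** Choose $0<\eta<1$ such that $W(|x|)<0$ on each set $\{r_i-\eta\le|x|\le r_i,\ |y|\le1\}$. Let $\psi:M\to[0,1]$ be supported in $\operatorname{Int}Q$ and equal to $1$ on each set $\{|x|\le r_i-\eta,\ |y|\le1/2\}$. Define
$$Z=(1-\psi)W-\psi\,(\log2)\,x\,\partial_x+bX .$$
Here $b$ is a function supported in the interior of the boxes, chosen so that
$$\alpha(Z)=-(\log\lambda)\,y\quad\text{on }Q.\tag{5}$$
This is possible because $\alpha(X)>0$. Property (Z2) follows from Lemma 4.3.

By (5), on $Q$ we have
$$Z(y)=(\log\lambda)\,(d\theta(Z)-1)\,y,\qquad |d\theta(Z)|<1/2 .$$
So $Z=Z^0$ near $C$, and $|y|$ decreases exponentially along orbits in $Q$. Moreover, $Z(|x|)<0$ on $S$ and on $Q\cap\{x\ne0,\ |y|\le1/2\}$. Hence $Z$ points strictly into $Q$ along $\partial Q$, and the orbits in $Q$ converge uniformly to $C$. This is (Z1).

The hyperplane field $\ker\alpha$ is integrable, since $d\alpha=(\log\lambda)\,d\theta\wedge\alpha$. So the Lie derivative of $\alpha$ along a field tangent to $\ker\alpha$ is a multiple of $\alpha$. The Lie derivative of $\alpha$ along $y\partial_y$ is $\alpha$ itself. By (5), the field $Z+(\log\lambda)y\partial_y$ is tangent to $\ker\alpha$ on $Q$, and (Z3) follows. $\square$

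By (Z1), the backward $Z$-orbit of any point $p\notin C$ eventually enters $M\setminus Q$ and stays there. Define
$$L(p)=DZ_t\big(\mathbb R\,X(Z_{-t}(p))\big)\qquad\text{for large }t .$$
By (Z2), neither this line nor its orientation depends on $t$. So $L$ is a smooth oriented line field on $M\setminus C$. It is invariant under $Z_t$, and it is spanned by $X$ on $B$.

If $p\in Q\setminus C$, its backward $Z$-orbit stays in $Q$ until it reaches $\partial Q\subset B$. At that point $L$ is spanned by $X$, and $\alpha(X)>0$. By (Z3),
$$\alpha\text{ is positive on }L\text{ over }Q\setminus C.\tag{6}$$

### 4.3. Stretching along the orbits

The set $K=Z_{-1}(B)$ is a compact subset of $M\setminus Q$.

**Lemma 4.5.** *There is a function $\tau$ with compact support in $M\setminus Q$ such that $X\tau\ge-1$ everywhere and $X\tau=-1$ on $K$.*

**Proof.** The forward $X$-orbit of a point $p\in K$ reaches $Q$, and just before doing so it is outside $K$. So $p$ lies in the interior of a flow box contained in $M\setminus Q$ whose final portion is disjoint from $K$.

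Let $\phi\ge0$ be a function supported in a small neighborhood of $p$. Choose $\hat\phi\ge0$ supported in the interior of that final portion, with the same integral as $\phi$ along each orbit of the flow box. Integrating along orbits gives a function with compact support in the flow box, whose derivative along $X$ is $\hat\phi-\phi$.

Now take finitely many such functions $\phi_j$ with $\sum\phi_j\le1$ everywhere and $\sum\phi_j=1$ on $K$. The sum of the corresponding primitives is the desired $\tau$. $\square$

For $0\le t<1$, define $s_t(p)=X_{t\tau(p)}(p)$. Then
$$Ds_t\big(X(p)\big)=\big(1+t\,X\tau(p)\big)\,X(s_t(p)),\qquad D_ps_t\equiv D_pX_{t\tau(p)}\pmod X.\tag{7}$$
Hence the $s_t$ are local diffeomorphisms. They form a continuous family starting at the identity, so they are diffeomorphisms. Each $s_t$ is the identity near $Q$ and preserves $\mathbb RX$, so it preserves $L$.

For a small $\varepsilon>0$, we set
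$$g=Z_1\circ s_{1-\varepsilon}^{-1}.$$

### 4.4. The map $g$ satisfies the hypotheses of the mechanism

On $Q$ we have $g=Z_1$, so (H1) follows from (Z1). The map $g$ preserves $L$, so (H2) follows from (6).

To check (H3), let $p\in R$. Since $Q$ lies in the basin of $C$, the orbit of $p$ stays in $M\setminus Q$, where $L=\mathbb RX$. By (7),
$$\|Dg|_{TM/L}\|\le\sigma\quad\text{at }p,$$
for a constant $\sigma>1$ which depends on $X$, $Z$ and $\max|\tau|$, but not on $\varepsilon$.

On the other hand, $s_{1-\varepsilon}^{-1}(p)=Z_{-1}(g(p))$ belongs to $K$. There the factor $1+(1-\varepsilon)X\tau$ in (7) equals $\varepsilon$. Hence
$$\|Dg|_{L(p)}\|\ge c_0/\varepsilon ,$$
with $c_0>0$ independent of $\varepsilon$. Choosing $\varepsilon<c_0/\sigma$ gives (H3).

### 4.5. Proof of Theorem 4.1

Let $f$ be the diffeomorphism given by Proposition 3.2. It is absolutely partially hyperbolic. By (a), it has a trapping region in the interior of a cylinder, which is an open ball. The isotopy $g_t=Z_t\circ s_{t(1-\varepsilon)}^{-1}$ satisfies the hypothesis of (b), so $f$ is isotopic to the identity.

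The map $s_{1-\varepsilon}$ moves points along orbit segments contained in $B$, hence by at most $\delta\max\|X\|$. A $Z$-orbit segment of length $1$ meets at most one box, so $Z_1$ moves points by at most $2\delta$. The map $H$ moves points by at most $\delta$. Therefore $f$ is as $C^0$-close to the identity as we wish, provided $\delta$ is small.

It remains to identify the homotopy class of $E^u$. Part (c) applies, by (6) and because $L=\mathbb RX$ on $B$. Let $e$ be a positive section of $E^u$, equal to $X$ outside the boxes.

In the first box of a cylinder, the direction of $e$, extended by $\partial_y$, defines an element $\kappa\in\pi_d(S^{d-1})$. By (c), the element defined by the second box is obtained from $\kappa$ by composing with a reflection both in the source and in the target. We claim that it equals $-\kappa$.

- If $d=3$, the reflection in the source changes the sign of the Hopf invariant, and the one in the target preserves it.
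- If $d\ge4$, the group is $\mathbb Z/2\mathbb Z$, so both reflections act trivially and $\kappa=-\kappa$.

The two contributions cancel. So in each cylinder $e$ is homotopic to $X$ relative to the boundary, through non-vanishing fields. $\square$

## 5. Failure of almost dynamical coherence

In this section $d=3$.

### 5.1. Trapping regions inside a ball

We use two known facts about a co-oriented codimension one foliation of a closed oriented 3-manifold.

- If it has a null-homotopic closed transversal, then it has a Reeb component. This is Novikov's theorem; see [So] and [CC, §9.1] for our regularity.
- If it has a Reeb component, then every transverse one-dimensional foliation has a closed leaf [BI, Lemma 2.2].

**Proposition 5.1.** *If a partially hyperbolic diffeomorphism of a closed 3-manifold has a trapping region contained in an open ball, then it is not almost dynamically coherent.*

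**Proof.** Suppose that a foliation $\mathcal F$ is transverse to $E^u$. The maximal invariant set of the trapping region is compact and is a union of unstable leaves. So it contains arbitrarily long unstable arcs whose endpoints, and whose unit tangent vectors at the endpoints, are arbitrarily close.

A $C^1$-small perturbation of such an arc is a closed curve transverse to $\mathcal F$. This curve lies in the ball, so it is null-homotopic.

Lift the curve and the two foliations to a finite cover on which $M$ and $E^u$ are oriented. The two facts above give a closed unstable leaf. This is impossible, since $f^{-1}$ contracts the unstable leaves uniformly. $\square$

Partial hyperbolicity and trapping regions persist under $C^1$-small perturbations. So Theorem 4.1 gives the following.

**Corollary 5.2.** *On every closed 3-manifold, the isotopy class of the identity contains a non-empty $C^1$-open set of partially hyperbolic diffeomorphisms which are not almost dynamically coherent.* $\square$

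**Remark.** For these maps $E^{cs}$ is co-oriented, and it is not even tangent to a branching foliation. Indeed, by [BI, Theorem 7.2] such a branching foliation would be approximated by true foliations, and these would be transverse to $E^u$. $\diamondsuit$

### 5.2. Derived from Anosov examples

**Theorem 5.3.** *Let $A\in SL(3,\mathbb Z)$ have a real eigenvalue $\nu$ larger than the moduli of the other two. Then there is an absolutely partially hyperbolic diffeomorphism $f$ of $\mathbb T^3$, isotopic to $A$ and equal to $A$ outside a ball, such that:*

- *no diffeomorphism $C^1$-close to $f$ is almost dynamically coherent;*
- *no path of partially hyperbolic diffeomorphisms joins $f$ to $A$.*

The theorem applies, for instance, to the square of any Anosov automorphism of $\mathbb T^3$ with one-dimensional unstable bundle.

**Proof.** Choose linear coordinates $(w,z)\in\mathbb R^2\times\mathbb R$ and a number $1<\mu<\nu$ such that $A(w,z)=(A'w,\nu z)$ with $\|A'\|<\mu$. Note that $\det A'>0$.

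**Step 1: an invariant circle.** We make a deformation in the style of Mañé [M]. By polar decomposition, there is a path $A'_t$ of invertible matrices of norm less than $\mu$, going from $A'$ to the identity.

Let $\beta:[0,\infty)\to[0,1]$ have small support, equal $1$ near $0$, and be such that $\sup|r\beta'(r)|$ is very small. The derivative of $w\mapsto A'_{t\beta(|w|)}w$ is then close to $A'_{t\beta(|w|)}$. So these maps are proper local diffeomorphisms of the plane, hence diffeomorphisms, and their derivatives have norm less than $\mu$. For $t=1$ the map is the identity on a closed disc $\Delta$ around $0$.

Identify $\Delta$ with $\mathbb D^2$ by a homothety, and use the coordinates $(\theta,x)$ of §3.1. Choose a diffeomorphism $j$ of $[-4,4]$ such that:

- $j$ is $C^0$-close to the identity, equals the identity near $\pm4$, and satisfies $0<j'\le\mu$;
- $j(x)=x/2$ near $0$, and $|j(x)|<|x|$ for $0<|x|\le3$.

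Continue the isotopy inside $\Delta$ by the maps $(\theta,x)\mapsto(\theta,(1-t)x+tj(x))$. Altogether we get a smooth isotopy $h_t$ which starts at $A'$, equals $A'$ outside a small disc, and satisfies $\|Dh_t\|\le\mu$. On $\Delta$ we have $h_1(\theta,x)=(\theta,j(x))$.

Let $b:\mathbb R\to[0,1]$ have small support and equal $1$ on an interval $[-\eta,\eta]$. Put
$$f_1(w,z)=(h_{b(z)}(w),\nu z)$$
near the origin, and $f_1=A$ elsewhere. This diffeomorphism multiplies $dz$ by $\nu$, and its derivative has norm at most $\mu<\nu$ on $\ker dz$. As in Lemma 2.1, it has a continuous invariant line field $L$ transverse to $\ker dz$, which is the limit of the forward iterates of $\mathbb R\partial_z$.

The set $\Omega=\Delta\times[-\eta,\eta]$ is mapped into itself by $f_1^{-1}$, and $f_1$ is a product map on it. Hence $L=\mathbb R\partial_z$ on $\Omega$.

**Step 2: making the circle attracting.** For small $\varepsilon>0$, put $y=z/\varepsilon$ and consider the box $\Delta\times\{|y|\le4\}\subset\Omega$. Choose an odd increasing diffeomorphism $k$ of $\mathbb R$ such that:

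- $k(y)=y/\lambda$ near $0$, and $k(y)<y$ for $0<y<1$;
- $k'(y)\ge\nu$ for $y\ge1$, and $k(y)=\nu y$ for $y\ge2$.

Let $0\le\psi\le1$ satisfy $\psi(x)=1$ for $|x|\le1$ and $\psi(x)=0$ for $|x|\ge2$. On $\Omega$, define
$$g(\theta,x,y)=\big(\theta,\ j(x),\ \psi(x)k(y)+(1-\psi(x))\,\nu y\big),$$
and put $g=f_1$ elsewhere.

Then $g=f_1\circ s$, where $s$ is supported in the box and preserves each vertical line. So $g$ preserves $L$, and (H1) and (H2) hold. Identifying $TM/L$ with $\ker dz$, we also have $\|Dg|_{TM/L}\|\le\mu$.

**Step 3: expansion outside the basin.** Measure the vectors of $L$ by $|dz|$. The set $\{|x|\le1,\ |y|<1\}$ lies in the basin of $C$. So at the points of $R$, the line $L$ is expanded by a factor of at least $\nu$, except possibly in
$$\mathcal T=\{1<|x|<2,\ |y|<2\}.$$
In $\mathcal T$ the factor is at least $c_1=\min k'\in(0,\nu)$.

Let $c_2=\max k'$, and choose $m$ with $j^m([-2,2])\subset[-1,1]$. The constants $c_1$, $c_2$ and $m$ do not depend on $\varepsilon$. Let $\ell$ be the largest integer with $2c_2^\ell\le\eta/\varepsilon$.

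An orbit that starts in $\mathcal T$ stays in $\Omega$ up to time $\ell$, and during that period it visits $\mathcal T$ at most $m$ times. So any $n$ consecutive points of an orbit include at most $m(n/\ell+1)$ points of $\mathcal T$. On $R$ we get
$$\|Dg^n|_L\|\ge\nu^n\,(c_1/\nu)^{m(n/\ell+1)} .$$
As $\varepsilon\to0$ we have $\ell\to\infty$. So for small $\varepsilon$, (H3) holds with $\sigma=\mu$ and $\rho=\nu(c_1/\nu)^{m/\ell}>\mu$.

**Step 4: conclusion.** Proposition 3.2 gives an absolutely partially hyperbolic diffeomorphism $f$ with a trapping region inside a ball. The map $A^{-1}f$ is supported in a small ball, so $f$ is isotopic to $A$ by Cerf's theorem. The first assertion follows from Proposition 5.1.

The automorphism $A$ is almost dynamically coherent, and this property is open and closed among partially hyperbolic diffeomorphisms [P1; P2, §4.2]. This gives the second assertion. $\square$

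## 6. Further questions

Theorem 4.1 concerns the isotopy class of the identity. In any other class, the unstable bundle provides an invariant homotopy class of line fields. We do not know whether there are further obstructions.

**Question 6.1.** Suppose that a diffeomorphism of a closed 3-manifold preserves a homotopy class of line fields. Is it isotopic to a partially hyperbolic diffeomorphism?

On the repelling set we control the rate of transverse expansion, but not the transverse dynamics itself.

**Question 6.2.** Does $S^3$ admit a structurally stable partially hyperbolic diffeomorphism?

## References

[BBI] M. Brin, D. Burago, S. Ivanov, *On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group*, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004.

[BI] D. Burago, S. Ivanov, *Partially hyperbolic diffeomorphisms of 3-manifolds with abelian fundamental groups*, J. Mod. Dyn. 2 (2008).

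[BPP] C. Bonatti, K. Parwani, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms I: dynamically coherent examples*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[BW] J. Birman, R. F. Williams, *Knotted periodic orbits in dynamical systems II: knot holders for fibered knots*, Contemp. Math. 20 (1983).

[C] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois ($\Gamma_4=0$)*, Lecture Notes in Math. 53, Springer, 1968.

[CC] A. Candel, L. Conlon, *Foliations II*, Graduate Studies in Math. 60, Amer. Math. Soc., 2003.

[DPU] L. J. Díaz, E. Pujals, R. Ures, *Partial hyperbolicity and robust transitivity*, Acta Math. 183 (1999).

[FPS] T. Fisher, R. Potrie, M. Sambarino, *Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov*, Math. Z. 278 (2014).

[FW] J. Franks, R. F. Williams, *Anomalous Anosov flows*, in Global Theory of Dynamical Systems, Lecture Notes in Math. 819, Springer, 1980.

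[GOR] A. Gogolev, P. Ontaneda, F. Rodriguez Hertz, *New partially hyperbolic dynamical systems I*, Acta Math. 215 (2015).

[HP] A. Hammerlindl, R. Potrie, *Partial hyperbolicity and classification: a survey*, Ergodic Theory Dynam. Systems 38 (2018).

[M] R. Mañé, *Contributions to the stability conjecture*, Topology 17 (1978).

[P1] R. Potrie, *Partial hyperbolicity and attracting regions in 3-dimensional manifolds*, PhD thesis, 2012, arXiv:1207.1822.

[P2] R. Potrie, *Partial hyperbolicity and foliations in $\mathbb T^3$*, J. Mod. Dyn. 9 (2015), arXiv:1206.2860.

[P3] R. Potrie, *Robust dynamics, invariant structures and topological classification*, Proc. ICM 2018, arXiv:1802.05291.

[S] P. A. Schweitzer, *Counterexamples to the Seifert conjecture and opening closed leaves of foliations*, Ann. of Math. 100 (1974).

[So] V. V. Solodov, *Components of topological foliations*, Math. USSR Sbornik 47 (1984).

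[W] F. W. Wilson, *On the minimal sets of non-singular vector fields*, Ann. of Math. 84 (1966).

[YY] J. Yang, B. Yu, *Classifying expanding attractors on figure eight knot complement space and non-transitive Anosov flows on Franks–Williams manifold*, arXiv:2004.08921.
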